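# Maximum Flow in Directed Planar Graphs in O(n log log n) Time, and Exact Min-Cut Oracles with Near-Linear Preprocessing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that computes a maximum $st$-flow and a minimum $st$-cut of a directed planar graph with real capacities in $O(n\log\log n)$ time. This improves the $O(n\log n)$ bound of Borradaile and Klein and matches the best bound for undirected planar graphs. For polynomially bounded integer capacities, we also give an exact all-pairs min-cut oracle with $\tilde O(n)$ preprocessing and $\tilde O(\sqrt n)$ query time, and an exact dynamic oracle with $\tilde O(n^{2/3})$ time per operation.

## 1. Introduction

Minimum cuts in *undirected* planar graphs are well understood. Wulff-Nilsen [W09] gave a constant-time min-cut oracle with subquadratic preprocessing, later improved to near-linear [BSW15]. Italiano, Nussbaum, Sankowski and Wulff-Nilsen [INSW11] compute a maximum flow in $O(n\log\log n)$ time, and support updates and cut queries in $\tilde O(n^{2/3})$ time. These methods use Gomory–Hu trees, or the fact that a minimum cut crosses a shortest dual path only once. Both tools fail in directed graphs.

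For *directed* planar graphs with general capacities, the best maximum-flow bound is $O(n\log n)$, due to Borradaile and Klein [BK09]. Mozes, Nikolaev, Nussbaum and Weimann [MNNW18] obtained $O(n\log\log n)$ for the global minimum cut and singled out the directed $st$-problem as the remaining case. For all pairs, Łącki, Nussbaum, Sankowski and Wulff-Nilsen [LNSW12] compute all values in $\tilde O(n^2)$ time, and Karczmarz [Ka24] gave the first nontrivial oracles. A recent account is in [F+26].

**Theorem 1.** A maximum $st$-flow and a minimum $st$-cut of an $n$-vertex planar digraph with nonnegative real capacities can be computed deterministically in $O(n\log\log n)$ time.

**Theorem 2.** For planar digraphs with integer capacities in $[0,C]$, there are deterministic data structures that return the exact minimum $st$-cut value for any pair $s,t$, with

- (a) $O(n\log^2 n)$ preprocessing time and space, and $\tilde O(\sqrt n\log^2(nC))$ query time; or
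- (b) $O(n\log n)$ preprocessing time, $O(n^{2/3}\log n)$ time per capacity change, and $\tilde O(n^{2/3}\log^2(nC))$ query time, all worst case.

**Theorem 3.** In a planar digraph with integer lengths at least $-C$, one can detect a negative cycle or compute single-source distances deterministically in $O(n(\log\log(nC))^2)$ time. Hence a perfect matching in a bipartite planar graph can be found in $O(n(\log\log n)^2)$ time.

Arithmetic operations and comparisons have unit cost, $C\ge1$, and $\tilde O$ hides a fixed power of $\log n$. In the last three rows of the table, the data are polynomially bounded integers.

| Problem on planar digraphs | Previous best | This paper |
|---|---|---|
| Maximum $st$-flow | $O(n\log n)$ [BK09] | $O(n\log\log n)$ |
| Exact oracle (preprocessing; query) | $\tilde O(nr)$; $\tilde O(n^{3/2}/r^{3/4})$ for $r\le n$ [Ka24] | $\tilde O(n)$; $\tilde O(\sqrt n)$ |
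| Dynamic oracle | $\tilde O(n^{6/7})$, approximate [Ka24] | $\tilde O(n^{2/3})$, exact |
| Negative-length shortest paths | $O(n\log n)$ [Ka24]; for real lengths [X26] | $O(n(\log\log n)^2)$ |

The question of [LNSW12], whether *constant* query time is possible after subquadratic preprocessing, is not settled here.

**Method and credit.** The proof has three ingredients.

1. *Negative cycles (Section 3).* We test a dense distance graph for negative cycles in time near-linear in its number $N$ of vertices. Karczmarz [Ka24] obtained $\tilde O(N^{3/2})$, used it for flow oracles, and asked for the near-linear bound. We follow the scaling method of [BNW22] and the overlapping ball growing of [Li25, HJS25]. Our version never truncates a weight or deletes an individual arc, so it preserves the Monge structure.
2. *Tables for all flow values (Section 4).* Dual distances in a piece that separates $s$ from $t$ depend on the flow value being tested. We show that a constant number of sheets of a suitable cover suffice for all values at once.
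3. *Exactness for real capacities (Sections 5 and 6).* A nearly maximum flow reveals a path that every minimum cut crosses exactly once. This makes Reif's divide and conquer [Re83] valid in a directed graph. Fast versions of that recursion appear in [INSW11, MNNW18]. We give one that also produces the directed flow.

## 2. Preliminaries

### 2.1 Flows and duality

By merging parallel arcs and adding edges of capacity zero, we assume that $G$ is a simple plane triangulation with $m\le 3n$ edges. Each edge has two opposite *darts* $d$, with capacities $c(d)\ge0$. Flows are antisymmetric functions on darts, and a flow $f$ is *feasible* if $f\le c$. A *unit flow* is an $st$-flow of value 1, not necessarily feasible. We regard an $st$-path as a unit flow. Let $\lambda$ be the maximum feasible value.

The vertices of the dual $G^*$ are the triangles of $G$. We identify each dart with the dual dart that crosses it from right to left. For a walk $Z$, $f(Z)$ is the sum of $f$ along $Z$. For a function $\pi$ on triangles, put $\nabla\pi(x\to y)=\pi(y)-\pi(x)$. We call $\pi$ *$\eta$-feasible* for weights $w$ if $w-\nabla\pi\ge-\eta$, and *feasible* if this holds with $\eta=0$.

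The following facts are standard for connected plane graphs [MN95].

- **(D1)** The circulations are exactly the functions $\nabla\pi$. So if $g$ is a unit flow and $\pi$ is feasible for $c-kg$, then $kg+\nabla\pi$ is a feasible flow of value $k$.
- **(D2)** For $k\ge 0$, the weights $c-kg$ have no negative dual cycle if and only if $k\le\lambda$. Some minimum cut is a simple dual cycle $Z$, and it satisfies $g(Z)=1$ and $c(Z)=\lambda$.

We use three algorithms for plane graphs of size $q$.

- A maximum flow can be found in $O(q\log q)$ time [BK09].
- A feasible flow can be made *acyclic*, meaning that its positive darts contain no cycle, in $O(q)$ time [KN11]. The result is feasible and has the same value. In an acyclic flow of value $F$, every vertex has inflow and outflow at most $F$.
- *Multiple-source shortest paths (MSSP).* For nonnegative lengths and a given face, after $O(q\log q)$ deterministic preprocessing, the distance from any vertex of the face to any vertex is available in $O(\log q)$ time [Kl05, EFL18]. Only additions, subtractions and comparisons are used, so lengths may be lexicographically ordered vectors of constant dimension.

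### 2.2 Divisions

Klein, Mozes and Sommer [KMS13] construct in $O(n)$ time a binary tree of depth $O(\log n)$ whose nodes are sets of triangles, called *regions*. The root contains all triangles, and children partition their parent. We split their constant-size leaves into single triangles. A *division* is a partition of the triangles into regions of the tree. The construction has these properties.

- Each region $R$ has a *rim* (in [KMS13], the edges on its holes). The rim has $\tilde O(\sqrt n)$ edges and at most $h=O(1)$ components. It contains every edge with exactly one side in $R$.
- In any division, each rim edge has its two sides in different regions. This holds because it lies on the separator of an ancestor.
- For each $r\le n$, one can extract an *$r$-division*: $O(n/r)$ regions, each with $O(r)$ triangles and $O(\sqrt r)$ rim edges.

Fix a division. Its *skeleton* $B$ is the union of its rims. A *terminal* is a triangle with an edge in $B$, and $N$ denotes the number of terminals. A *piece* is a component of $G^*-B$. The pieces inside a region depend only on that region.

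The plane dual $G_P$ of a piece $P$ is obtained from $G$ by contracting all edges not in $P$. So each face of $P$ is a set of vertices of $G$. A face is either a single vertex, all of whose edges are in $P$, or it contains a component of the rim. In the second case we call it a *hole*. There are at most $h$ holes, and every terminal of $P$ lies on one.

### 2.3 Monge graphs

A real matrix is *Monge* if $A_{ij}+A_{i'j'}\le A_{ij'}+A_{i'j}$ whenever $i<i'$ and $j<j'$. A *block* is a Monge matrix whose rows and columns are labelled by vertices. Each entry is an arc from its row vertex to its column vertex.

A *Monge graph* is a union of blocks in which each vertex occurs $O(\log n)$ times and each entry can be evaluated in $O(\log n)$ time. A single arc is a $1\times1$ block. The class is closed under reversing all arcs, adding a constant to all weights, reweighting by a potential, and taking induced subgraphs. The induced subgraph $H[X]$ can be set up in $\tilde O(|X|)$ time.

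The next lemma is due to [FR06, MW10]. We include a proof of the form we need.

**Lemma 4.** Let $P$ be a connected plane graph of size $q$, with nonnegative lengths on all darts and with terminals on $O(1)$ faces. In $O(q\log q)$ time one can build a Monge graph on the terminals such that:

- the weight of every arc is the length of a walk in $P$ between its ends;
- between distinct terminals, the least arc weight is their distance.

*Proof.* List the terminals of one face in cyclic order and split the list into halves. Paths with interleaved ends meet, so the distances from one half to the other, listed in reverse, form a Monge matrix. Recurse on the halves. MSSP evaluates the entries.

For two faces $\alpha\ne\beta$, take a simple shortest path $Q_0$ from a vertex of $\alpha$ to a vertex of $\beta$. Its lifts cut the universal cover of the annulus between $\alpha$ and $\beta$ into sheets. Given $u\in\alpha$ and $v\in\beta$, choose a simple shortest $uv$-path $Q$ with the fewest edges outside $Q_0$. If two vertices occur in the same order on $Q$ and $Q_0$, the two paths agree between them.

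Suppose that a subpath $Q[z,z']$, internally disjoint from $Q_0$, runs from one lift of $Q_0$ to the next. Then $z'$ precedes $z$ on $Q_0$, and the cycle $Q[z,z']\cup Q_0[z',z]$ separates $\alpha$ from $\beta$. Before the common subpath ending at $z$, the path $Q$ can meet $Q_0$ only beyond $z$. That part of $Q$ lies strictly on the $\alpha$-side of the cycle, while that part of $Q_0$ lies on the $\beta$-side, so they do not meet. The same argument applies after the common subpath starting at $z'$.

Thus $Q$ passes between lifts at most once, and it lifts into five consecutive sheets centred at its start. In the union of these sheets, the lifts of $\alpha$ and $\beta$ occupy two intervals of the outer face. The distances between them form a block, evaluated by MSSP. ∎

We apply Lemma 4 to disconnected graphs one component at a time. It also applies with negative lengths if a feasible potential is given.

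Our algorithms keep labels $\tau(v)\in\mathbb R\cup\{\infty\}$. To *pull* $v$ is to replace $\tau(v)$ by the minimum of $\tau(v)$ and all values $\tau(u)+w(u,v)$.

**Lemma 5.** In a Monge graph with $N$ vertices, after $\tilde O(N)$ initialization, each of the following takes $\tilde O(1)$ amortized time:

- changing a label, or pulling a vertex;
- inserting a vertex into a set $Y$, or deleting one;
- finding an arc $(u,v)$ with $v\in Y$ that minimizes $\tau(u)+w(u,v)$.

*Proof.* It suffices to treat one block and combine the answers in a heap. Keep a balanced binary tree over its rows, storing only the ancestors of rows with finite labels. By the Monge property, the first row minimizing $\tau(u)+A_{uj}$ is nondecreasing in $j$. Each node can therefore store one threshold column, at which the best row passes from its first child to its second. A query follows the thresholds down the tree. An update recomputes them along one root path by binary search.

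This gives dynamic nearest-neighbour queries in $\tilde O(1)$ time, and transposing gives them in the other direction. Eppstein [Ep95] shows that, for an arbitrary binary function, such structures maintain the closest pair with an amortized overhead of $O(\log^2N)$. ∎

Consequently Dijkstra's algorithm costs $\tilde O(1)$ amortized time per settled vertex. It can be paused, and undone, at the same cost.

## 3. Negative cycles in Monge graphs

**Theorem 6.** Let $H$ be a Monge graph with $N$ vertices and real weights $w\ge-W$, and let $0<\eta\le W$. In $\tilde O(N\log(2W/\eta))$ time one can deterministically either report, correctly, that $H$ has a negative cycle, or find an $\eta$-feasible potential.

Put $\Lambda=\lceil\log_2N\rceil+1$.

**Lemma 7.** Let $H$ be a Monge graph with $N$ vertices and weights $\ell\ge0$. Let $X$ be a set of vertices, $\Delta>0$, and $\rho=\Delta/(4\Lambda^2)$. In $\tilde O(|X|)$ time one can find a sequence $X_1,\dots,X_q$ of subsets of $X$ such that:

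1. $\sum_i|X_i|\le(1+2/\Lambda)|X|$.
2. For each $i$, either $|X_i|\le\frac34|X|$, or all distances in $H$ between vertices of $X_i$ are at most $\Delta/2$.
3. The vertex sequence of any path of length at most $\rho$ in $H[X]$ splits into consecutive, possibly empty, segments lying in $X_1,\dots,X_q$, in that order.

*Proof.* Maintain a remaining set $U$, initially $X$. Pick $u\in U$, and let $A_i$ be the ball of radius $i\rho$ around $u$ in $H[U]$. Stop at the first $i\ge0$ with $|A_{i+1}|\le(1+1/\Lambda)|A_i|$. Call $A=A_i$ the *core* and $\hat A=A_{i+1}$ the *ball*. Since $(1+1/\Lambda)^{\Lambda^2}>N$, the ball has radius at most $\Delta/4$.

Run this search forwards and backwards from $u$, alternating one settled vertex at a time. If either search finishes with $|\hat A|\le|X|/2$, abandon the other, output $\hat A$, delete $A$ from $U$, and continue. This costs $\tilde O(|A|)$. In the sequence, a forward ball goes after all sets output later, and a backward ball goes before them.

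Otherwise both searches finish with balls larger than $|X|/2$. Denote the forward ball by $\hat A^+$ and the backward ball by $\hat A^-$. Output the following three sets, in this order, and stop:
$$U\setminus A^+,\qquad \hat A^+\cap\hat A^-,\qquad \hat A^+\setminus A^-.$$
Both cores have more than $|X|/4$ vertices, so the first and third sets have size at most $\frac34|X|$. Vertices of the middle set are within distance $\Delta/2$ of each other, via $u$. This proves (2).

The three sizes sum to at most $|U|+(|A^+|+|A^-|)/\Lambda$. The earlier cores are disjoint from each other and from $U$. This proves (1).

For (3), consider a path of length at most $\rho$ in $H[U]$. Before its first visit to a forward core it lies in $U\setminus A$, and from that visit on it lies in $\hat A$. Symmetrically, up to its last visit to a backward core it lies in $\hat A$, and afterwards it lies in $U\setminus A$. Induction gives (3). In the final step, apply the forward observation first and then apply the backward one to the suffix. ∎

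*Proof of Theorem 6.* It suffices to halve $W$ in $\tilde O(N)$ time by reweighting. Scale so that $w\ge-2$, and put
$$\ell=w+2\ge0,\qquad w'=w+1.$$
We seek a feasible potential for $w'$. Assume for now that $w$ has no negative cycle.

Call $X$ *$\Delta$-bounded* if every simple path $Q$ in $H[X]$ with $w'(Q)<0$ has at most $\Delta$ arcs. Such a path satisfies $\ell(Q)<|Q|\le\Delta$. The whole vertex set is $N$-bounded, and subsets inherit boundedness.

If all $\ell$-distances between vertices of $X$ are at most $\Delta/2$, then $X$ is $(\Delta/2)$-bounded. Indeed, $w'(Q)<0$ means $w(Q)<-|Q|$, and $Q$ can be closed by a walk of $w$-weight at most $\Delta/2$.

For a $\Delta$-bounded set $X$, we compute a feasible potential on $H[X]$ recursively. If $\Delta<1$, return zero. Otherwise apply Lemma 7 and recurse on each nonempty $X_i$, with parameter $\Delta$ if $|X_i|\le\frac34|X|$ and with $\Delta/2$ otherwise.

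Next set $\tau=0$ on $X$ and perform $4\Lambda^2+1$ *sweeps* with weights $w'$. A sweep processes $i=1,\dots,q$ in order. It pulls every vertex of $X_i$ in $H[X]$. It then runs Dijkstra's algorithm in $H[X_i]$ from the current labels, using the potential found for $X_i$. One sweep costs $\tilde O(|X|)$.

By property (3), one sweep propagates labels along any arc followed by a path of $\ell$-length at most $\rho$. A path of $\ell$-length at most $\Delta$ splits greedily into at most $\Delta/\rho+1$ paths of length at most $\rho$, joined by single arcs. So after the sweeps, $\tau(v)$ is the least $w'$-weight of a path in $H[X]$ ending at $v$. This is a feasible potential.

The recursion has depth $O(\Lambda)$. By property (1), each level has total size $(1+2/\Lambda)^{O(\Lambda)}N=O(N)$. The total time is $\tilde O(N)$.

The time bound holds even if there is a negative cycle, provided each Dijkstra run settles each vertex only once. At the end we check feasibility with $N$ pulls. If the check fails, $w$ has a negative cycle. ∎

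## 4. Testing a flow value

### 4.1 A constant number of sheets suffices

Let $P$ be a piece and let $\alpha\ne\beta$ be holes of $P$. Compute an acyclic maximum flow $f$ from $\alpha$ to $\beta$ in $G_P$, and let $F$ be its value. If $s\in\alpha$ and $t\in\beta$, then $\lambda\le F$, because $G_P$ is a contraction of $G$. In particular $F=0$ implies $\lambda=0$, so assume $F>0$.

The sum of $f$ around any closed walk of $P$ is a multiple of $F$. Define $\theta(x)\in[0,F)$ as the sum of $f$, modulo $F$, along a walk from a fixed root to $x$. Then
$$f=\nabla\theta+Fg_P,$$
where $g_P$ is a unit flow from $\alpha$ to $\beta$ in $G_P$ with values in $\{-1,0,1\}$. Since $|f|\le F$, one traversal of $P$ computes $\theta$ and $g_P$.

**Lemma 8.** Let $s\in\alpha$ and $t\in\beta$, and let $Z$ be a simple dual cycle that is a minimum $st$-cut of $G$. Every subpath $Q$ of $Z$ inside $P$ satisfies $|g_P(Q)|\le 2h+2$.

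*Proof.* Let $S$ be the source side of $Z$. Let $S'$ consist of the vertices of $G_P$ that are not holes and belong to $S$. By conservation, the net flow of $f$ out of $S'$ is zero.

Compare this net flow with $f(Z\cap P)$. An edge with no end in a hole contributes equally to both. For any other edge, the two contributions differ by at most the absolute flow on that edge. The absolute flows at one hole total at most $2F$. Hence $|f(Z\cap P)|\le2hF$.

The positive terms of $f(Z\cap P)$ total at most $c(Z)=\lambda\le F$. Therefore
$$\sum_{d\in Z\cap P}|f(d)|\le(2h+2)F.$$
Since $|\nabla\theta(Q)|<F$, the integer $g_P(Q)$ has absolute value less than $2h+3$. ∎

Put $K=2h+2$. The *window* of $(P,\alpha,\beta)$ has vertices $(x,i)$ for $x\in V(P)$ and $|i|\le K$. Each dart $d=x\to y$ gives darts $(x,i)\to(y,i+g_P(d))$ of length $c(d)$, whenever both ends exist.

The window is planar, since it is a subgraph of the lift of $P$ to the universal cover of the sphere punctured in $\alpha$ and $\beta$. In that lift, $\alpha$ and $\beta$ each give one face. Along the boundary of any other hole, $|f|$ sums to at most $2F$, so the index $i$ varies by at most 2. Thus only $O(K)$ lifts of each hole meet the window.

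It follows that the lifted terminals lie on $O(1)$ faces of each component of the window, and Lemma 4 applies.

To *prepare* a piece, apply Lemma 4 to it and to its $O(h^2)$ windows. For each ordered pair of holes, also store $F$ and the net outflow of $g_P$ at each skeleton vertex of the triangles of $P$. This takes $O(|P|\log|P|)$ time. It does not depend on $s$, on $t$, or on capacities outside $P$.

### 4.2 The test graph

**Lemma 9.** Suppose that the pieces of a division are prepared and that $s,t$ lie on its skeleton. In $\tilde O(N)$ time one can compute a bound $F_*\in[\lambda,\infty]$. Given $0<k\le F_*$, one can build in $\tilde O(N)$ time a Monge graph $H_k$ on the terminals, with weights at least $-O(nk)$, such that:

- if $k\le\lambda$, then $H_k$ has no negative cycle;
- if $k>\lambda$, then $H_k$ has a simple cycle of weight at most $\lambda-k$.

*Proof.* We first find, for every piece $P$, the holes $\alpha_P\ni s$ and $\beta_P\ni t$. Run breadth-first search in the incidence graph between components of $B$ and pieces, starting from the component of $s$. The parent of $P$ is joined to $s$ without using edges of $P$, so it lies in $\alpha_P$. Do the same for $t$.

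Call $P$ *separating* if $\alpha_P\ne\beta_P$. Let $F_*$ be the least stored value $F$ over the separating pieces, or $\infty$ if there are none. If $F_*=0$ we are done. Otherwise use the stored $g_P$ for each separating piece, and put $g_P=0$ for the others.

There is a unit $st$-flow $g$ that agrees with every $g_P$. To see this, take any unit flow $g_0$. On each piece, $g_P-g_0$ is a circulation of $G_P$, so it equals $\nabla\psi$ for some $\psi$ on $V(P)$. The pieces partition the triangles, so these functions combine into one $\psi$, and $g_0+\nabla\psi$ has the required property.

The conservation equations for the unknown values of $g$ on $B$ are therefore solvable. Using the stored outflows, we solve them on a spanning forest of $B$ in $O(N)$ time. The values obtained are $O(n)$ in absolute value.

The graph $H_k$ consists of:

- each skeleton dart $d$, with weight $c(d)-kg(d)$;
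- the blocks of each nonseparating piece;
- the window blocks of each separating piece, where an entry from $(x,i)$ to $(y,j)$ is decreased by $k(j-i)$ and read as an arc $x\to y$.

The last modification adds row and column offsets, so it preserves the Monge property. Each arc weight is the $(c-kg)$-weight of a dual walk. The first claim now follows from (D2).

Suppose $k>\lambda$, and take $Z$ as in (D2). If $Z$ lay inside one piece, that piece would be separating with $F=\lambda<k$, which is impossible. So $Z$ splits into skeleton darts and paths between terminals inside pieces. By Lemma 8, each such path in a separating piece lifts into the window, starting at index 0. Replacing the paths by arcs gives a simple cycle of weight at most $c(Z)-kg(Z)=\lambda-k$. ∎

Applying Theorem 6 to $H_k$ gives a **test** that correctly concludes either $k>\lambda$ or $k\le\lambda+N\eta$.

*Proof of Theorem 2.* With integer capacities and $\eta=1/(2N)$, the test decides whether an integer $k$ is at most $\lambda$. Binary search in $[0,\min(F_*,nC)]$ then finds $\lambda$ in $\tilde O(N\log^2(nC))$ time.

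(a) Prepare the pieces of every region of the tree, in $O(n\log^2n)$ total time. Given $s$ and $t$, choose a triangle at each. These leaves, together with the $O(\log n)$ regions hanging off their root paths, form a division. Its skeleton contains $s$ and $t$, and $N=\tilde O(\sqrt n)$.

(b) Prepare an $r$-division with $r=n^{2/3}$. After a capacity change, prepare the affected piece again, if there is one. For a query, temporarily split one region at $s$ and one at $t$ into single triangles. Then $N=O(n/\sqrt r+r)=O(n^{2/3})$. ∎

## 5. A nearly maximum flow

We now prove Theorem 1. Take an $r$-division in which $r$ is a sufficiently large fixed power of $\log n$, so that every $\tilde O(N)$ term below is $O(n)$. Split one region at $s$ and one at $t$ into triangles. Work of $O(|P|\log|P|)$ per piece totals $O(n\log r)=O(n\log\log n)$.

For weights $w$ on dual darts, let $D(w)$ be the Monge graph consisting of the skeleton darts and the blocks of Lemma 4 for all pieces.

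**Lemma 10.** Given a unit flow $g$ and $0\le k\le\lambda$, one can compute a feasible potential for $c-kg$ on each piece, and the graph $D(c-kg)$, in $O(n\log r)$ time.

*Proof.* In $G_P$, the restriction of $kg$ is either a circulation or a flow of value $k$ from $\alpha_P$ to $\beta_P$. Take a feasible flow $f$ in $G_P$ with the same net outflows: zero, or a scaled maximum flow. By (D1), $f-kg=\nabla\pi$ for some $\pi$. This $\pi$ is feasible because $f\le c$. Now apply Lemma 4. ∎

**Lemma 11.** In $O(n\log\log n)$ time one can either determine that $\lambda=0$ or find a feasible flow of value greater than $(1-\frac1{2m})\lambda$.

*Proof.* Let $\mu$ be the largest bottleneck capacity of an $st$-path. It can be computed in $O(n\log^*n)$ time [GT88], and $\mu\le\lambda\le m\mu$. Assume $\mu>0$, and put $\eta=\mu/(20m^2)$. Note that $N\le m$.

Prepare the pieces. Use the test to bisect $[0,\min(F_*,m\mu)]$ until the interval has length at most $m\eta$. This takes $O(\log n)$ tests, each with $W/\eta=n^{O(1)}$. The upper end of the interval stays at least $\lambda$, and the lower end $k_0$ stays at most $\lambda+m\eta$. So $k=\max(0,k_0-m\eta)$ satisfies
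$$\lambda-2m\eta\le k\le\lambda.$$

Let $g$ be any simple $st$-path. Lemma 10 and Theorem 6 give an $\eta$-feasible potential $\pi$ for $D(c-kg)$. Extend it by one Dijkstra run in each piece, with distances taken under $c-kg$:
$$\pi'(y)=\min\{\pi(x)+\operatorname{dist}_P(x,y): x\text{ a terminal of }P\}.$$
Then $\pi'$ is feasible inside the pieces. On terminals $\pi-\eta\le\pi'\le\pi$, so $\pi'$ is $2\eta$-feasible on the skeleton. Thus $kg+\nabla\pi'$ is a flow of value $k$ that is feasible for $c+2\eta$.

Make this flow acyclic, and truncate each positive value to its capacity. The truncation removes a total amount $\sigma\le2m\eta$. Restore conservation at the vertices other than $s,t$ in two linear-time passes.

1. In reverse topological order, reduce the inflow of each vertex that has a surplus. This increases no deficit and does not change the inflow of $t$.
2. In topological order, reduce the outflow of each vertex that has a deficit. The deficits total at most $\sigma$.

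The result is feasible and has value at least $k-2\sigma\ge\lambda-6m\eta>(1-\frac1{2m})\lambda$. ∎

Let $f_0$ be this flow and $|f_0|$ its value. The darts with $f_0(d)\ge|f_0|/m$ contain a simple $st$-path $\gamma$, since otherwise some cut would carry less than $|f_0|$. In the residual network $c-f_0$, every reversed dart of $\gamma$ has capacity at least
$$|f_0|/m>\lambda/(2m)>\lambda-|f_0|.$$
The last quantity is the maximum residual flow value.

Theorem 1 therefore follows by applying the next proposition to the residual network. Once a maximum flow is known, one graph search gives a minimum cut.

## 6. The exact flow

**Proposition 12.** Given a simple $st$-path $\gamma$ all of whose reversed darts have capacity greater than $\lambda$, a maximum flow can be computed in $O(n\log\log n)$ time.

### 6.1 Setup

Let $\gamma$ have vertices $s=v_0,\dots,v_p=t$ and darts $e_i=v_{i-1}\to v_i$. In the dual, write $e_i=y_i\to x_i$.

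Raise the capacities of the reversed darts of $\gamma$ to a number greater than $p+1$ times the total capacity. This does not change $\lambda$. An acyclic flow of value $\lambda$ that is feasible for the new capacities is also feasible for the old ones.

We may assume that no edge of $\gamma$ is in the skeleton. If $e_i\in B$, split $x_i$ into three triangles by a new vertex and three edges of capacity zero. Move the new triangle on $e_i$ into the region of $y_i$, and replace $e_i$ in all rims by the other two sides of that triangle. Doing this for each such edge in turn changes sizes by a constant factor and preserves the number of rim components.

Let $G^\circ$ be $G^*$ without the edges of $\gamma$. It is connected, because $\gamma$ contains no cycle. Write $\operatorname{dist}$ for distance in $G^\circ$ under $c$. The cycle in (D2) contains no reversed dart of $\gamma$, so it contains exactly one $e_i$. Together with (D2), this gives
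$$\lambda=\min_i\big(c(e_i)+\operatorname{dist}(x_i,y_i)\big).\tag{1}$$

When choosing shortest paths in $G^\circ$, we break ties by the number of darts. Formally, $d$ has the lexicographic length $(c(d),1)$, so all lengths are positive.

Let $H$ be the Monge graph formed by the skeleton darts and the blocks of Lemma 4 for the graphs $P-\gamma$. Its weights are nonnegative. Since $\gamma$ is connected, all the triangles $x_i,y_i$ in one component of $P-\gamma$ lie on one face of that component. So MSSP gives distances inside $P-\gamma$ between any terminals and any of these triangles in $O(\log r)$ time.

### 6.2 Nested cuts

Cut the sphere open along $\gamma$. This yields a triangulated disk $\hat G$ whose inner dual is $G^\circ$. Its boundary consists of two copies of $\gamma$: the *$x$-side*, which borders the triangles $x_i$, and the *$y$-side*.

For $1\le i,j\le p$, an *$(i,j)$-set* is a set of vertices of $\hat G$ that contains exactly $v_0,\dots,v_{i-1}$ on the $x$-side and exactly $v_0,\dots,v_{j-1}$ on the $y$-side. Its *cost* is the total length of the non-boundary darts leaving it. The cost is submodular.

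By cut–cycle duality, these darts form a path from $x_i$ to $y_j$ together with some cycles. Conversely, every simple path from $x_i$ to $y_j$ arises from an $(i,j)$-set. Lengths are positive, so the minimum-cost, or *optimal*, $(i,j)$-sets correspond exactly to the shortest paths.

We will choose nested optimal $(q,q)$-sets $S_q$ for certain indices $q$. Put $S_0=\emptyset$ and $S_{p+1}=V(\hat G)$. Suppose that $a<b$ and that $S_a\subseteq S_b$ have been chosen. For the interval $[a,b]$, make the following definitions.

- An endpoint in $\hat G$ of a skeleton edge is *free* if it lies in $S_b\setminus S_a$.
- A skeleton edge is *free* if it has a free endpoint.
- A skeleton edge is *forced* if it has one endpoint in $S_a$ and the other outside $S_b$.
- $X_{ab}$ is the set of terminals bordering free or forced edges.

**Lemma 13.** Let $a\le i,j\le b$ and let $S$ be an optimal $(i,j)$-set. Then $(S\cup S_a)\cap S_b$ is also an optimal $(i,j)$-set. Consequently, some shortest path from $x_i$ to $y_j$ uses every forced edge and uses no skeleton edges other than free and forced ones.

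*Proof.* If $a\ge1$, then $S\cap S_a$ is an $(a,a)$-set, so it costs at least as much as $S_a$. By submodularity, the $(i,j)$-set $S\cup S_a$ costs at most as much as $S$. Intersecting with $S_b$ is symmetric. The resulting set lies between $S_a$ and $S_b$, which gives the last claim. ∎

### 6.3 The recursion tree

Build a binary tree of intervals with root $[0,p+1]$. A node $[a,b]$ is a leaf if it has a forced edge, or has no free edge, or has $b=a+1$. Otherwise it has the *pivot* $q=\lfloor(a+b)/2\rfloor$. We then choose $S_q$ between $S_a$ and $S_b$ and create the children $[a,q]$ and $[q,b]$.

We never store a whole set $S_q$. A node stores only its free and forced edges, and for each of their endpoints whether it is in $S_a$, free, or outside $S_b$.

The nodes of one level have disjoint sets of free endpoints, so an edge is free in at most two of them. An internal node has no forced edge, and every free or forced edge of a child is free in its parent. Hence
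$$\sum_{[a,b]}\big(1+|X_{ab}|\big)=O(N\log n).\tag{2}$$

**Lemma 14.** After $O(n\log r)$ preprocessing, an internal node $[a,b]$ with pivot $q$ can compute $\operatorname{dist}(x_q,y_q)$ and create its children in $\tilde O(|X_{ab}|)$ time.

*Proof.* Put $X=X_{ab}$. By Lemma 13, some shortest path from $x_q$ to $y_q$ uses only skeleton darts with both ends in $X$.

Label the terminals of $X$ in the piece of $x_q$ by their distances from $x_q$ inside that piece, avoiding $\gamma$. Run Dijkstra's algorithm in $H[X]$, and finish inside the piece of $y_q$. Also consider the distance from $x_q$ to $y_q$ inside a single piece. This finds a shortest path $Q$, represented by $O(|X|)$ skeleton darts and paths inside pieces.

Let $S$ be the optimal set corresponding to $Q$, and put $S_q=(S\cup S_a)\cap S_b$. It remains to decide which free endpoints belong to $S$. Membership is known on the boundary of $\hat G$. For any other vertex, it is determined by the parity of the number of times $Q$ crosses a walk from that vertex to the boundary.

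We fix these walks during preprocessing. For each region and each pair of components of $B\cup\gamma$, choose a path of $G$ joining them inside the region, with no inner vertex on $B\cup\gamma$, if one exists. Call it a *seam*. A region meets $O(1)$ components of $B\cup\gamma$, so it has $O(1)$ seams, and they are found in linear time.

Since $G$ is connected, the union of $B$, $\gamma$ and the seams is connected. We can therefore choose a forest with $O(N)$ links, each a skeleton edge or a whole seam, that joins every endpoint of a skeleton edge to a root on the boundary of $\hat G$.

In the MSSP structures of each piece, append to the length of each dart a 0/1 vector recording which seams of its region contain its edge. A distance query now also returns how often some shortest path crosses each seam. So $O(|X|)$ queries list all links that $Q$ crosses an odd number of times.

Mark these links. The parity of the marks on a root path is available in $O(\log n)$ time from a prefix-sum tree over an Euler tour of the forest. Query each free endpoint, and then remove the marks. ∎

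By (2), the whole tree is built in $O(n\log r)+\tilde O(N)$ time.

### 6.4 The flow value

We evaluate (1). The pivots have already been treated. Every other index $i$ lies strictly inside the interval of a leaf.

If that leaf has no forced edge, then it has no free edge either. By Lemma 13, some shortest path from $x_i$ to $y_i$ then lies inside one piece. One MSSP query per index covers all these cases, in $O(n\log r)$ total time.

For leaves with a forced edge, take two copies of $\hat G$ and glue the $y$-side of copy 0 to the $x$-side of copy 1. The inner dual consists of two copies of $G^\circ$, joined by the darts $(y_i,0)\to(x_i,1)$ and their reverses.

Each component of the preimage of a rim either touches the boundary of the glued disk or is a complete copy of a rim component. So in the preimage of a piece, the terminals lie on $O(1)$ faces of each component. Lemma 4 and the skeleton darts thus give a Monge graph $H^{(2)}$ on two copies of the terminals, in $O(n\log r)$ time.

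For each leaf $[a,b]$ with a forced edge, choose a terminal $z$ bordering that edge. Compute the distance from $(z,0)$ to $(z,1)$ in $H^{(2)}[X_{ab}\times\{0,1\}]$.

Any such path projects to a closed dual walk $Z$ with $\gamma(Z)=1$, so its length is at least $\lambda$ by (D2). On the other hand, for each $a<i<b$, Lemma 13 gives a shortest path from $x_i$ to $y_i$ through $z$ whose skeleton darts have their ends in $X_{ab}$. Hence the computed distance is at most $c(e_i)+\operatorname{dist}(x_i,y_i)$.

The least of all the values found is therefore $\lambda$. By (2), the searches take $\tilde O(N)$ time in total.

### 6.5 The flow

Put $w=c-\lambda\gamma$. By (D2), $w$ has no negative cycle. By (D1), it suffices to compute all $w$-distances from $x_1$.

Build $D=D(w)$ by Lemma 10. Label the terminals in the piece of $x_1$ by their $w$-distances from $x_1$ inside that piece, and label all other terminals $\infty$. Visit the nodes of the recursion tree in order: left subtree, node, right subtree. Finish with one extra node whose set $X$ contains all terminals. At a node with terminal set $X$:

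1. pull every vertex of $X$ in $D$;
2. run Dijkstra's algorithm in $H[X]$ from the current labels.

By Lemma 5 and (2), this takes $\tilde O(N)$ time.

**Lemma 15.** At the end, the label of every terminal is its $w$-distance from $x_1$.

*Proof.* Every finite label is the weight of a walk from $x_1$, so no label is too small. Fix a terminal and a simple shortest path to it. Because of the raised capacities, this path uses no reversed dart of $\gamma$. Write it as
$$Q_0\,e_{i_1}\,Q_1\,e_{i_2}\cdots e_{i_L}\,Q_L,\qquad i_0=1,$$
where each *stretch* $Q_l$ lies in $G^\circ$. For $l<L$, the stretch $Q_l$ runs from $x_{i_l}$ to $y_{i_{l+1}}$.

*The indices increase.* They are distinct because the path is simple, so $i_0<i_1$. Suppose $i_{l-1}<i_l>i_{l+1}$. Then $x_{i_{l-1}},x_{i_l},y_{i_l},y_{i_{l+1}}$ occur in this cyclic order around the disk. So $Q_{l-1}$ meets $Q_l$, contradicting simplicity.

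*Assigning stretches to nodes.* For $l<L$, put $i=i_l$ and $j=i_{l+1}$, and descend from the root. At pivot $q$, go left if $j\le q$, go right if $i\ge q$, and otherwise stop. Assign $Q_l$ to the node $[a,b]$ that is reached. It satisfies $a\le i<j\le b$. Replace $Q_l$ by the path given by Lemma 13 for this node. The whole walk remains shortest. Assign $Q_L$ to the extra node.

Represent each internal node by its pivot and each leaf $[a,b]$ by the open interval $(a,b)$. These sets are disjoint, and the nodes are visited in their left-to-right order. The set representing the node of $Q_l$ meets $(i_l,i_{l+1})$. So the stretches are assigned in visiting order, and only a leaf with $b>a+1$ can receive more than one.

If such a leaf has no forced edge, its stretches contain no skeleton darts. If it has a forced edge, all its stretches pass through a common terminal. In that case delete the closed walk between the visits of the first and last of them to this terminal. There is no negative cycle, so the walk remains shortest, and these stretches merge into one.

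Now each node has at most one stretch containing skeleton darts, and those darts have both ends in the node's set $X$.

*Propagation.* We show by induction that after such a node is processed, the head of the last skeleton dart of its stretch has the correct label.

The walk reaches the tail of the first skeleton dart of the stretch inside a single piece, starting either from $x_1$ or from the head of the preceding skeleton dart. So that tail has the correct label after step 1. From there to the head of the last skeleton dart, the walk avoids $\gamma$ and changes pieces only at terminals of $X$. Hence $H[X]$ contains a path of no greater weight, and step 2 sets the correct label.

At the extra node, the same argument continues to the target terminal. If $Q_L$ has no skeleton dart, the initialization or step 1 already gives the target its correct label. ∎

One more Dijkstra run in each piece, using the potentials of Lemma 10, extends the labels to the distances $\pi$ from $x_1$ to all triangles. By (D1), $\lambda\gamma+\nabla\pi$ is a maximum flow for the raised capacities. Making it acyclic gives a maximum flow for the original capacities.

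The total time is $O(n\log r)+\tilde O(N)=O(n\log\log n)$. This proves Proposition 12 and Theorem 1. ∎

## 7. Negative lengths

*Proof of Theorem 3.* We may assume that the input is connected. Give missing reverse arcs a prohibitively large length. Duplicate edges and split vertices by zero-length edges so that the graph becomes the dual of a simple triangulation. These standard steps take linear time.

Take an $r$-division with $r=\min\{n,(\log(nC))^{b}\}$, where $b$ is a large constant. In each piece, find a feasible potential or detect a negative cycle in $O(|P|\log^2|P|)$ time [MW10]. This costs $O(n\log^2r)$ in total. If $r=n$, apply that algorithm to the whole graph instead.

Otherwise build $D(w)$ and apply Theorem 6 with $\eta=1/(2N)$, in $O(n)$ time. If it returns a potential, every simple cycle of $D(w)$ has weight at least $-1/2$, and hence at least 0.

Using this potential, run Dijkstra's algorithm with weights $w+\eta$ and all initial labels zero. A simple path gains less than 1 from the added $\eta$'s, so rounding the labels down gives an exactly feasible potential for $D(w)$. Extend it into the pieces as in Lemma 11. Finish with the linear-time planar algorithm for nonnegative lengths [HKRS97].

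Miller and Naor [MN95] reduce bipartite planar perfect matching to one such computation with $C=O(n)$. ∎

The recent preprint [X26] gives an $O(n\log n)$ algorithm for real lengths. Using it inside the pieces in place of [MW10] improves the two bounds of Theorem 3 to $O(n\log\log(nC))$ and $O(n\log\log n)$. Nothing else in this paper depends on it.
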